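\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{On the realizability of groups by finite complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

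\begin{abstract}
We solve Kahn's realizability problem for finite complexes with arbitrary fundamental group. A group is isomorphic to the group $\E(X)$ of self-homotopy equivalences of a finite connected CW-complex $X$ if and only if it is countable and recursively presented, and then $X$ can be chosen of dimension six. In particular, finite complexes realize all finitely presented groups, and the groups of rational points of all linear algebraic groups over $\Q$. The proof goes through the solution of the corresponding problem in group theory: the same groups are exactly the outer automorphism groups of finitely presented groups.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Every algebraic invariant of spaces comes with a realizability problem, which is to describe the values it takes. For the group $\E(X)$ of homotopy classes of self-homotopy equivalences, this problem goes back to D.~Kahn \cite{Kahn}; see also \cite{Ark}. Costoya and Viruel realized all finite groups by simply-connected rational spaces \cite{CV1}. In \cite{CV2} they realized finite group actions and a family of infinite orthogonal groups, and proposed this as a step towards arbitrary groups. Realizations of arbitrary groups by simply-connected local spaces have since been given in the preprints of Benkhalifa \cite{Ben} and Bai--Yang--Liu \cite{BYL}. Finite group actions have also been realized by non-Hausdorff spaces \cite{CGV}.

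None of these constructions produces compact polyhedra. There are only countably many homotopy types of those, so they cannot realize every group, and the problem becomes one of characterization.

\begin{question}[Realizability by finite complexes]\label{question}
Which groups are isomorphic to $\E(X)$ for a finite connected CW-complex $X$?
\end{question}

If $X$ is simply-connected, then $\E(X)$ is commensurable, up to finite kernel, with an arithmetic group \cite{Su,Wil}. It is still finitely presented if $X$ is virtually nilpotent \cite{DDK}. Outside that class, Frank and Kahn showed that $\E(X)$ need not be finitely generated \cite{FK}, and Kojima realized all finite groups by closed hyperbolic $3$-manifolds \cite{Koj}. To our knowledge, it was not known whether every finitely presented group occurs.

Since $\E(K(\Lambda,1))=\Out(\Lambda)$, there is a parallel problem in group theory. Every group is an outer automorphism group \cite{Mat}, and Bumagin and Wise proved that every countable group is $\Out(\Lambda)$ for a finitely generated $\Lambda$ \cite{BW}; see also \cite{Logan}. These results leave open which groups occur when $\Lambda$ is finitely presented.

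We answer both questions. Call a group \emph{recursively presented} if it has a presentation with generators $g_0,g_1,g_2,\ldots$ and a recursively enumerable set of relators. Such a group is countable, but need not be finitely generated.

\begin{theorem}\label{main}
For a group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ is recursively presented.
\item $G\cong\E(X)$ for a finite connected CW-complex $X$.
\item $G\cong\E(X)$ for infinitely many homotopy types of finite connected CW-complexes $X$ of dimension $6$.
\item $G\cong\Out(\Lambda)$ for a finitely presented group $\Lambda$.
\end{enumerate}
\end{theorem}

The proof has two steps. In Section \ref{groups} we express $G$ as a centralizer, and then as the full outer automorphism group of an amalgam $\Lambda$, Theorem \ref{thm:out}. This does not yet answer Question \ref{question}, because $K(\Lambda,1)$ is infinite dimensional and its skeleta have unwanted self-equivalences. In Section \ref{model} we remove them with finitely many cells, without creating new ones, Theorem \ref{thm:complex}. The guiding idea comes from \cite{CV2}, where the forms that must be preserved are written into the differential of the top generator of a Sullivan algebra. Here we write cochains into the attaching maps of the top cells of the product of a skeleton with an acyclic complex.

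By the results quoted above, $X$ cannot in general be simply-connected. We also make no attempt to prescribe a homotopy group as a module, as is done in \cite{CV2}. On the other hand, the groups of rational points considered there, some of them up to finite index, are now realized exactly and by finite complexes. This and other consequences are in Section \ref{examples}.

\medskip
Throughout, $\E(X)$ consists of free homotopy classes, modules are left modules, and unadorned tensor products are over $\Z$.

\section{Recursively presented groups as outer automorphism groups}\label{groups}

We refer to \cite{LS} for combinatorial group theory and to \cite{Serre} for actions on trees, which are always without inversions. A group is \emph{of type $F_n$} if it has a classifying space with finite $n$-skeleton, so type $F_2$ means finitely presented. The fundamental group of a finite graph of groups, with vertex and edge groups of type $F_n$, is of type $F_n$.

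The Higman--Neumann--Neumann construction \cite[IV.3]{LS} embeds a recursively presented group in a recursively presented group on two generators, and sends $g_i$ to a word computable from $i$. Higman \cite{Hig} constructed a finitely presented group containing all finitely generated recursively presented groups. We need the following improvement.

\begin{proposition}\label{prop:universal}
For every $n\geq2$ there is a group $U$ of type $F_n$ in which every finitely generated recursively presented group embeds.
\end{proposition}

This is a weak form of the main result of the recent preprint \cite{OAI}, where $U$ is of type $F_\infty$, and we claim no novelty for it. A short proof is included in Section \ref{lemmas}, so that Theorem \ref{main} does not depend on \cite{OAI}.

For the rest of this section, fix $n\geq 2$ and a recursively presented group $G$.

\begin{lemma}\label{lem:centralizer}
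There is an infinite group $\Gamma$ of type $F_n$, containing $\Z/3$, with non-trivial elements $t_1,t_2$ whose common centralizer is isomorphic to $G$.
\end{lemma}

\begin{proof}
Take $U$ as in Proposition \ref{prop:universal}. Then $G$ embeds in $U$ as the subgroup generated by a computable sequence of words. Hence the double $U*_GU$ is finitely generated and recursively presented, and it embeds in $U$ in turn. This gives subgroups $U_1,U_2\leq U$, both isomorphic to $U$, with $U_1\cap U_2\cong G$. The group
$$\Gamma=\langle U,t_1,t_2\mid [t_1,U_1]=[t_2,U_2]=1\rangle$$
is of type $F_n$, and $\Z/3\leq U\leq\Gamma$. In its Bass--Serre tree, the axes of $t_1$ and $t_2$ pass through the vertex $U$ and have no edge in common. An element commuting with $t_1$ and $t_2$ preserves both axes, so it lies in $U$. By Britton's lemma, an element of $U$ commutes with $t_i$ if and only if it lies in $U_i$.
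\end{proof}

We identify $G$ with this centralizer. Let $F$ be the free group on $x,y$, and put
$$A=(\Gamma*F)\times F^5,$$
where $F^5$ is the direct product of five copies of $F$.

\begin{lemma}\label{lem:A}
The group $A$ has finitely generated free subgroups $C$ and $D$, of different ranks at least $2$, such that the following hold.
\begin{enumerate}
\item The centralizer of $C$ in $A$ is $G$.
\item An automorphism of $A$ that fixes $D$ pointwise is the identity.
\end{enumerate}
Moreover:
\begin{enumerate}
\setcounter{enumi}{2}
\item Every subgroup of finite index in $A$ has trivial centralizer in $A$.
\item If $A$ acts on a tree and the edge stabilizers are free groups, then $A$ fixes a vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar x,\bar y\in F^5$ be the diagonal copies of $x,y$. Their common centralizer in $F^5$ is trivial, so the free group $C=\langle(t_1,\bar x),(t_2,\bar y)\rangle$ satisfies (1). For every $k\geq1$, the elements $(x,\bar x)^k$ and $(y,\bar y)^k$ have trivial common centralizer in $A$. This proves (3), and shows that $D_0=\langle(x,\bar x),(y,\bar y)\rangle$ has trivial centralizer.

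As $\Gamma$ is infinite, we can choose generators $u_1,\ldots,u_m$ of $\Gamma\times F^5$ whose first coordinates $\gamma_1,\ldots,\gamma_m$ are distinct and non-trivial. Let $D$ be generated by $D_0$ and the subgroups $u_iD_0u_i^{-1}$. Its $2m+2$ generators project to a basis of the free subgroup
$$F*\gamma_1F\gamma_1^{-1}*\cdots*\gamma_mF\gamma_m^{-1}\leq\Gamma*F,$$
so $D$ is free of rank $2m+2$. If $\varphi\in\Aut(A)$ fixes $D$ pointwise, then $u_i^{-1}\varphi(u_i)$ centralizes $D_0$, whence $\varphi(u_i)=u_i$. Since $D_0$ and the $u_i$ generate $A$, we get (2).

For (4), write $A=A_1\times A_2$ with $A_1=(\Gamma*F)\times F^2$ and $A_2=F^3$. Each factor contains $\Z^3$. If one factor contained a hyperbolic element, the other would act by translations on its axis, and a copy of $\Z^2$ would fix an edge. Hence both factors consist of elliptic elements. Being finitely generated, each fixes a vertex \cite[I.6.5]{Serre}. Since they commute, they fix a common vertex.
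\end{proof}

We now hold $C$ and $D$ in place by attaching rigid groups to them. Lemma \ref{lem:R} provides a non-elementary torsion-free hyperbolic group $R$ with Serre's property FA and a finite $2$-dimensional classifying space. It also provides a free subgroup $E\leq R$ of any given finite positive rank such that
\begin{equation}\label{eq:rigid}
\parbox{0.8\textwidth}{$E$ is malnormal in $R$, and every automorphism of $R$ that maps $E$ onto itself is conjugation by an element of $E$.}
\end{equation}

\begin{definition}\label{def:Lambda}
Let $R_1,R_2$ be copies of $R$. Identify $D$ with a subgroup of $R_1$, and $C$ with a subgroup of $R_2$, both satisfying \eqref{eq:rigid}. We set
$$\Lambda=R_1*_DA*_CR_2 .$$
For $g\in G$, let $\tau_g\in\Aut(\Lambda)$ be the identity on $R_1$ and on $A$, and $\tau_g(r)=g^{-1}rg$ for $r\in R_2$.
\end{definition}

The automorphism $\tau_g$ is well defined because $g$ centralizes $C$, and $\tau_g\tau_h=\tau_{gh}$. Such twists are a standard part of the automorphism group of a graph of groups \cite{BJ}. Here they account for every outer automorphism.

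\begin{theorem}\label{thm:out}
The group $\Lambda$ is of type $F_n$, and $g\mapsto\tau_g$ induces an isomorphism $G\cong\Out(\Lambda)$. Every subgroup of finite index in $A$ has trivial centralizer in $\Lambda$.
\end{theorem}

\begin{proof}
The first assertion is clear. Let $T$ be the Bass--Serre tree of $\Lambda$, and let $v,w_1,w_2$ be the vertices with stabilizers $A,R_1,R_2$. Every edge joins a translate of $v$ to a translate of some $w_i$. Edge stabilizers are free, so a subgroup that is not free fixes at most one vertex. In particular, the centralizer of a finite index subgroup of $A$ fixes $v$, and is trivial by Lemma \ref{lem:A}(3).

If $\tau_g$ is inner, the conjugating element centralizes $A$, so $\tau_g=\id$. Then $g$ centralizes $R_2$. It therefore fixes $w_2$ and lies in the centre of $R_2$, which is trivial. This proves injectivity.

Now let $\varphi\in\Aut(\Lambda)$. By Lemma \ref{lem:A}(4) and property FA, both $\varphi$ and $\varphi^{-1}$ map every vertex stabilizer into a vertex stabilizer. No vertex stabilizer fixes a second vertex, so $\varphi$ permutes these stabilizers. As $A\not\cong R$, after composing with an inner automorphism we may assume that $\varphi(A)=A$.

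The group $\varphi(R_i)$ is the stabilizer of a translate $w_i'$ of $w_1$ or $w_2$. The non-trivial group $\varphi(A\cap R_i)$ fixes the segment $[v,w_i']$. By malnormality, no interior vertex of this segment is a translate of $w_1$ or $w_2$, so the segment is an edge. Its stabilizer is isomorphic to $A\cap R_i$, and $C\not\cong D$. Therefore $w_i'\in Aw_i$.

Conjugating by an element of $A$, we arrange that $\varphi(R_1)=R_1$, and thus $\varphi(D)=D$. By \eqref{eq:rigid}, a further conjugation by an element of $D$ makes $\varphi$ the identity on $R_1$. Lemma \ref{lem:A}(2) then shows that $\varphi$ is the identity on $A$. The same argument shows that $\varphi|_{R_2}$ is conjugation by an element of $A$. This element centralizes $C$, since $\varphi|_C=\id$. By Lemma \ref{lem:A}(1), $\varphi=\tau_g$ for some $g\in G$.
\end{proof}

\section{Kahn's problem for finite complexes}\label{model}

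We keep the notation of Section \ref{groups}, with $n=4$. The complex that realizes $G$ is a modification of a product $Y\times K$. We first describe the two factors. The technical facts about them are proved in Section \ref{lemmas}.

Let $Y_A$ be the wedge of a finite $4$-skeleton of a $K(A,1)$ with $\ell\geq1$ copies of $S^4$. It is again the $4$-skeleton of a $K(A,1)$. Join finite $2$-dimensional classifying spaces for $R_1$ and $R_2$ to $Y_A$ by cylinders on finite graphs representing $D$ and $C$. The resulting finite complex $Y$ is the $4$-skeleton of a $K(\Lambda,1)$, and all its cells outside $Y_A$ have dimension at most $2$. We choose the base point in $Y_A$ and put
$$\Pi=\pi_4(Y)=H_4(\widetilde Y)\subset C_4(\widetilde Y).$$
Let $e_1,\ldots,e_r$ be the $4$-cells of $Y$, with $e_1$ one of the added spheres. We lift them to $\widetilde Y_A\subset\widetilde Y$ and regard them as a $\Z\Lambda$-basis of $C_4(\widetilde Y)$. Note that $e_1\in\Pi$. Choose generators $z_1,\ldots,z_s$ of $A$, and define $\Z\Lambda$-linear maps $\delta_1,\ldots,\delta_{r+s}\colon C_4(\widetilde Y)\to\Z\Lambda$ by
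$$\xi=\sum_{j=1}^r\delta_j(\xi)e_j,\qquad \delta_{r+i}(\xi)=\delta_1(\xi)z_i\quad(1\leq i\leq s).$$

The second factor $K$ is the presentation complex of Higman's group
$$H=\langle a,b,c,d\mid bab^{-1}=a^2,\ cbc^{-1}=b^2,\ dcd^{-1}=c^2,\ ada^{-1}=d^2\rangle .$$
It is acyclic and aspherical \cite{DV}. Let $\varepsilon$ be the $2$-cell of the last relation, with a fixed lift to $\widetilde K$. Put $q=ac^2$ and
$$W=\Z H/\Z H(q-2)=\bigoplus_{h\in H/\langle q\rangle}\Z[\tfrac12]\,hw_0,$$
where $w_0$ is the class of $1$. Let $\omega_i\in H^2(K;W)$ be the class of the cochain with value $a^iw_0$ on $\varepsilon$ and $0$ on the other three $2$-cells. By Lemma \ref{lem:W}, the $\omega_i$ are linearly independent, and $H^j(K;W)=0$ for $j\neq2$.

Finally, put
$$Z=Y\times K,\qquad \pi=\Lambda\times H,\qquad N=\Z\Lambda\otimes W=\Z\pi/\Z\pi(q-2).$$

\begin{definition}\label{def:X}
Let $\iota$ be the class of $S^5$ in $\pi_5(Z^{(5)}\vee S^5)$. The complex $X$ is obtained from $Z^{(5)}\vee S^5$ by attaching
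\begin{itemize}
\item one $6$-cell along $(q-2)\iota$;
\item the $6$-cells of $Z$ along their original attaching classes, except that to the class of $e_j\times\varepsilon$ we add $\lambda_j\iota$, where
$$\lambda_j=\sum_{i=1}^{r+s}\delta_i(e_j)\otimes a^i\in\Z[A\times H].$$
\end{itemize}
All attaching maps are taken in $(Y_A\times K)^{(5)}\vee S^5$. We write $X_A$ for the union of this subcomplex with the $6$-cells.
\end{definition}

Thus $X$ is a finite $6$-dimensional complex with fundamental group $\pi$, and it contains $Y=Y\times\{*\}$. The collapse $Z^{(5)}\vee S^5\to Z^{(5)}$ extends to a map $p\colon X\to Z$ that gives an exact sequence
\begin{equation}\label{eq:chains}
0\longrightarrow S_*\longrightarrow C_*(\widetilde X)\longrightarrow C_*(\widetilde Z)\longrightarrow0 .
\end{equation}
Here $S_6=S_5=\Z\pi$, the other $S_j$ vanish, and the differential is right multiplication by $q-2$, which is injective. Since $\widetilde Z\simeq\widetilde Y$, the non-zero reduced homology groups of $\widetilde X$ are $H_4(\widetilde X)=\Pi$ and $H_5(\widetilde X)=N$.

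The homotopy fibre $\Phi$ of $p$ is therefore $4$-connected. The Serre exact sequence of $\Phi\to\widetilde X\to\widetilde Z$ gives $H_5(\Phi)\cong H_5(\widetilde X)$ and $H_6(\Phi)=0$. As $N\otimes\Z/2=0$, Whitehead's exact sequence yields
\begin{equation}\label{eq:fibre}
\pi_5(\Phi)\cong H_5(\widetilde X)=N,\qquad\pi_6(\Phi)=0 .
\end{equation}
The inclusion $Z^{(5)}\subset X$ is a partial section of $p$. Its obstruction cocycle assigns to a $6$-cell of $\widetilde Z$ the class in $H_5(\widetilde X)$ of its original attaching map. Up to sign, the primary obstruction to a section of $p$ is thus
\begin{equation}\label{eq:kappa}
\kappa=\sum_{i=1}^{r+s}[\delta_i]\times\omega_i\in H^6(Z;N).
\end{equation}

\begin{theorem}\label{thm:complex}
The natural homomorphism $\E(X)\to\Out(\pi)$ is injective, and its image consists of the classes of $\tau_g\times\id_H$ for $g\in G$. Hence $\E(X)\cong G$.
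\end{theorem}

\begin{proof}
\emph{Step 1: every $\tau_g\times\id_H$ is realized.} The cells of $Y$ outside $Y_A$ have dimension at most $2$, so there is a cellular map $h_g\colon Y\to Y$ which is the identity on $Y_A$ and induces $\tau_g$. Since $\pi_2(Y)=0$, there is a cellular homotopy $h_gh_{g^{-1}}\simeq\id$ relative to $Y_A$. We have $X=X_A\cup Z^{(4)}$. Define $f_g\colon X\to X$ to be the identity on $X_A$ and $h_g\times\id$ on $Z^{(4)}$. The product of the homotopy with $\id_K$ moves $Z^{(4)}$ inside $Z^{(5)}\subset X$, so $f_gf_{g^{-1}}\simeq\id$ for every $g$. Thus $f_g$ is an equivalence inducing $\tau_g\times\id_H$.

\smallskip
\emph{Step 2: no other outer automorphism is realized.} Let $f$ be a based self-equivalence of $X$. It induces $\varphi\in\Aut(\pi)$ and $\varphi$-semilinear automorphisms $\alpha$ of $\Pi=H_4(\widetilde X)$ and $\beta$ of $N=H_5(\widetilde X)$. The kernel of the action of $\pi$ on $\Pi$ is $H$, because $\Pi\supset\Z\Lambda e_1$. The centralizer of $H$ in $\pi$ is $\Lambda$, because $H$ has trivial centre (Lemma \ref{lem:q}). Hence $\varphi=\varphi_\Lambda\times\varphi_H$.

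The non-zero element $\beta(1\otimes w_0)$ is multiplied by $2$ under $\varphi_H(q)$. As an $H$-module, $N$ is a direct sum of copies of $W$, so $\varphi_H$ is inner by Lemma \ref{lem:W}(1). By Theorem \ref{thm:out}, the image of $\E(X)$ is as stated and is isomorphic to $G$.

It remains to prove that $f\simeq\id$ when $\varphi$ is inner. After a free homotopy we may assume that $\varphi=\id$. From now on, maps and homotopies are based.

\smallskip
\emph{Step 3: $f$ covers a self-map of $Z$.} We claim that two maps $X\to Y$ are homotopic if both induce the projection $\pi\to\Lambda$ and they agree on $\pi_4$.

Let $M$ be a $\Lambda$-module, with trivial action of $H$. Then $q-2$ acts on $M$ as $-1$, so $\Hom_\pi(S_*,M)$ is acyclic. By \eqref{eq:chains} and the acyclicity of $K$, restriction is an isomorphism $H^*(X;M)\cong H^*(Y;M)$. The obstructions to a homotopy between our two maps therefore lie in the groups $H^j(Y;\pi_j(Y))$ with $j\geq2$, which vanish for $j\ne4$. The obstruction in $H^4(Y;\Pi)$ restricts on $\Pi$ to the difference of the maps induced on $\pi_4$. It vanishes because $H^4(Y;\Pi)\to\Hom_\Lambda(\Pi,\Pi)$ is injective, by Lemma \ref{lem:Y}(2). This proves the claim.

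Let $f_Y\colon Y\to Y$ be the restriction to $Y$ of the first component of $pf$. It induces the identity on $\Lambda$ and $\alpha$ on $\Pi$. The claim and the asphericity of $K$ give
\begin{equation}\label{eq:square}
pf\simeq(f_Y\times\id)\,p .
\end{equation}
They also give $pf\simeq p$ if $\alpha=\id$.

\smallskip
\emph{Step 4: $\alpha$ and $\beta$ are identity maps.} By Lemma \ref{lem:W}(1), $\beta(1\otimes w_0)=u\otimes w_0$ for some $u\in\Z[\frac12]\Lambda$. Hence $\beta(\lambda\otimes w)=\lambda u\otimes w$ for all $\lambda\in\Z\Lambda$ and $w\in W$. By \eqref{eq:square} and the naturality of the primary obstruction,
$$(f_Y\times\id)^*\kappa=\beta_*\kappa .$$
Evaluating the first variable on a cycle $\xi\in\Pi$ defines a homomorphism $H^6(Z;N)\to\Z\Lambda\otimes H^2(K;W)$. Applying it and using \eqref{eq:kappa}, we obtain
$$\sum_i\delta_i(\alpha\xi)\otimes\omega_i=\sum_i\delta_i(\xi)u\otimes\omega_i .$$
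The $\omega_i$ are linearly independent, so in $\Q\Lambda$ we have
\begin{equation}\label{eq:u}
\delta_i(\alpha\xi)=\delta_i(\xi)u\qquad\text{for all }\xi\in\Pi\text{ and }1\leq i\leq r+s .
\end{equation}
Take $\xi=e_1$. The equation for $\delta_1$ reads $\delta_1(\alpha e_1)=u$, so $u\in\Z\Lambda$. The equation for $\delta_{r+i}$ then reads $uz_i=z_iu$. Thus conjugation by $A$ permutes the finite support of $u$, and each element of the support centralizes a finite index subgroup of $A$. By Theorem \ref{thm:out}, $u\in\Z$.

The equations \eqref{eq:u} with $i\leq r$ now say that the automorphism $\alpha$ is multiplication by the integer $u$. As $\Pi$ is a non-zero free abelian group, $u=\pm1$. Lemma \ref{lem:Y}(3), applied to $f_Y$, excludes $u=-1$.

\smallskip
\emph{Step 5: $f$ is homotopic to the identity.} We now know that $pf\simeq p$. Replacing $p$ by a fibration and lifting this homotopy, we may regard $f$ and $\id$ as two lifts of the same map $X\to Z$. Since $X$ has dimension $6$, \eqref{eq:fibre} shows that the only obstruction to a vertical homotopy between them is their difference class $\Delta\in H^5(X;N)$.

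The value of $\Delta$ on $S^5\subset X$ is $\pm(\beta-\id)(1\otimes w_0)=0$. By \eqref{eq:chains}, $\Delta$ therefore comes from $H^5(Z;N)$. The groups $H^j(K;N)=\Z\Lambda\otimes H^j(K;W)$ vanish for $j\neq2$, so the spectral sequence of $Z\to Y$ gives
$$H^5(Z;N)\cong H^3\big(Y;\Z\Lambda\otimes H^2(K;W)\big).$$
This is zero by Lemma \ref{lem:Y}(1). Hence $\Delta=0$ and $f\simeq\id$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{thm:out} gives (1)$\Rightarrow$(4). Theorem \ref{thm:complex} gives (1)$\Rightarrow$(3), since $\chi(X)=\chi(Y)$ increases with $\ell$. Clearly (3)$\Rightarrow$(2).

For (2)$\Rightarrow$(1), we may assume that $X$ is a finite simplicial complex. Every self-map is represented by a simplicial map from an iterated barycentric subdivision of $X$ to $X$. From two such representatives one can compute a representative of the composite. Two representatives are homotopic if and only if they lie in the same contiguity class after further subdivision \cite[\S3.5]{Spanier}, and this is a recursively enumerable condition. We can therefore enumerate the representatives $f_0,f_1,\ldots$ that have a homotopy inverse, and then all the relations $f_if_j\simeq f_k$ that hold among them. These generators and relations present $\E(X)$.

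The proof of (4)$\Rightarrow$(1) is the same. An endomorphism of a finitely presented group is represented by a tuple of words, and composition is computable. The tuples that define endomorphisms form a recursively enumerable set, and so do the pairs of tuples that define conjugate endomorphisms.
\end{proof}

\section{Linear algebraic groups and other examples}\label{examples}

A group whose elements can be listed so that multiplication is computable is recursively presented, by its multiplication table. This applies to any subgroup of $\GL_m(\Q)$ defined by polynomial equations.

\begin{corollary}\label{cor:algebraic}
For every linear algebraic group $\mathbf G$ over $\Q$, there is a finite $6$-dimensional complex $X$ with $\E(X)\cong\mathbf G(\Q)$.
\end{corollary}

This covers the orthogonal group of an arbitrary family of rational forms, with no diagonalizability hypothesis. It also covers the simple groups that are realized up to finite index, by rational spaces, in \cite[Section 4]{CV2}.

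\begin{example}
The groups $\Q$ and $\Q/\Z$, the free Burnside groups of finite rank, and Grigorchuk's first group are all realized by finite complexes. So is every finitely presented group, including those with unsolvable word problem. Realizing Higman's universal finitely presented group, we obtain a single finite complex $X_0$ such that $\E(X)$ embeds in $\E(X_0)$ for every finite connected complex $X$.
\end{example}

\begin{remark}
For simply-connected spaces, free and based homotopies give the same group. In Theorem \ref{main} the use of free homotopies is essential. Suppose that the group of based self-equivalences of a finite connected complex $X$ is the infinite alternating group, which is recursively presented, simple and not finitely generated. The image of $\pi_1(X)$ in it is a finitely generated normal subgroup, hence trivial. Then $X$ is a simple space and its based and free groups agree. This contradicts the finite presentability proved in \cite{DDK}.
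\end{remark}

We do not know whether the dimension $6$ can be lowered, or whether $X$ can always be chosen to be a closed manifold.

\section{Lemmas about groups and modules}\label{lemmas}

This section contains the auxiliary results used above. We begin with Proposition \ref{prop:universal}. Its proof combines commuting copies of a group with an ascending HNN extension, in the spirit of the mitotic groups of \cite{BDH}. The first lemma is a characteristic $p$ relative of Gleason's theorem on measures on projections.

\begin{lemma}\label{lem:measure}
Let $p$ be a prime and $V$ an $\F_p$-vector space of countably infinite dimension. Let $\mu$ be a function from the non-zero idempotents of $\End(V)$ to an abelian group, such that $\mu(e+e')=\mu(e)+\mu(e')$ whenever $ee'=e'e=0$. Then $p\,\mu(1)=0$.
\end{lemma}

\begin{proof}
First consider such a function on the matrix ring $M_3(\F_p)$. The idempotents whose image is a given line form an affine plane. Given a point $e$ of this plane and independent directions $\nu,\nu'$, there is a basis in which $e=E_{11}$, $\nu=E_{12}$ and $\nu'=E_{13}$. For $x,y\in\F_p$,
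$$1=(e+x\nu+y\nu')+(E_{22}-xE_{12})+(E_{33}-yE_{13})$$
is a sum of orthogonal idempotents. So $\mu(e+x\nu+y\nu')$ is the sum of a function of $x$ and a function of $y$. Consequently the function $e\mapsto\mu(e+\nu)-\mu(e)$ is invariant under translation by every $\nu'$ independent of $\nu$. These vectors generate all translations, so the function is constant. Summing it along a line in the direction $\nu$ shows that the constant is killed by $p$.

Thus $p\mu$ takes equal values on rank one idempotents with the same image. By transposition, it also takes equal values on those with the same kernel. The chain $E_{11}$, $E_{11}+E_{12}$, $E_{21}+E_{22}$, $E_{22}$ gives $p\mu(E_{11})=p\mu(E_{22})$.

In $\End(V)$, three orthogonal idempotents of infinite rank with sum $1$ are the diagonal matrix units of a copy of $M_3(\F_p)$, so they have the same value under $p\mu$. Write $1=e_1+e_2+e_3+e_4$ with the $e_i$ orthogonal idempotents of infinite rank. Then the $p\mu(e_i)$ are all equal, and $p\mu(e_1+e_2)=p\mu(e_3)$. Hence they all vanish.
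\end{proof}

\begin{lemma}\label{lem:kill}
Every finite connected complex $P$ is contained in a finite connected complex $P'$ such that the inclusion is injective on $\pi_1$ and zero on $\pi_n$ for all $n\geq2$.
\end{lemma}

\begin{proof}
Fix a prime $p$ and take $V$ as above. Applying Lemma \ref{lem:measure} to the universal $\mu$, we see that $p\mu(1)=0$ is an integral linear combination of finitely many relations $\mu(e+e')=\mu(e)+\mu(e')$. Take a wedge of copies $P_e$ of $P$, one for each idempotent that occurs in them. For each of these relations, glue in $P\times P$ by identifying its axes with $P_e$ and $P_{e'}$. Then glue in a reduced cylinder on $P$ from a cellular approximation of the diagonal of $P\times P$ to $P_{e+e'}$. Call the resulting finite complex $P(p)$.

The homomorphisms $\mu(e)\colon\pi_n(P)\to\pi_n(P(p))$ given by the copies $P_e$ satisfy the chosen relations. So the inclusion $P=P_1\subset P(p)$ induces on $\pi_n$ a homomorphism killed by $p$.

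Write $J=\pi_1(P)$, and define representations of $J$ on $V\otimes\F_pJ$ by
$$\rho_e(g)=(1-e)\otimes1+e\otimes g .$$
For orthogonal $e,e'$, the images of $\rho_e$ and $\rho_{e'}$ commute, and $\rho_e(g)\rho_{e'}(g)=\rho_{e+e'}(g)$. By van Kampen's theorem, the $\rho_e$ define a representation of $\pi_1(P(p))$. Since $\rho_1$ is faithful, $J$ injects into $\pi_1(P(p))$. The complex $P'=P(2)\cup_PP(3)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:universal}]
The case $n=2$ is Higman's theorem. Suppose that $U$ works for $n$, and let $P$ be a finite $n$-skeleton of a $K(U,1)$. Take $P'$ as in Lemma \ref{lem:kill}. The finitely presented group $\pi_1(P')$ embeds in $U$. Realize this embedding by a based cellular map from the $(n+1)$-skeleton of $P'$ to $K(U,1)$. Its image lies in a complex $P''$ obtained from $P$ by attaching finitely many $(n+1)$-cells.

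The restriction $P\to P''$ of this map is injective on $\pi_1$ and zero on $\pi_n$, so it extends to $h\colon P''\to P''$. The map $h$ is also zero on $\pi_n$, because the inclusion $P\subset P''$ is surjective on $\pi_n$. The mapping torus of $h$ is a finite complex. Its fundamental group is an ascending HNN extension of $U$, and so contains $U$. Its infinite cyclic cover is the telescope of $h$, whose homotopy groups vanish in degrees $2,\ldots,n$. Hence that fundamental group is of type $F_{n+1}$.
\end{proof}

Next we construct the group $R$ of Definition \ref{def:Lambda}.

\begin{lemma}\label{lem:R}
There is a non-elementary torsion-free hyperbolic group $R$, with property FA and a finite $2$-dimensional classifying space, which contains a free subgroup $E$ satisfying \eqref{eq:rigid} of every finite rank $k\geq1$.
\end{lemma}

\begin{proof}
With probability tending to one, a random group at density between $0$ and $1/2$ is non-elementary, torsion-free and hyperbolic, with aspherical presentation complex \cite{Oll}, and it has property FA \cite{DGP}. Let $R$ be such a group. A hyperbolic group with infinite outer automorphism group splits non-trivially, by work of Paulin, Rips and Bestvina--Feighn \cite{BF}. So $\Out(R)$ is finite.

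The centre of $R$ is trivial, and we regard $R$ as a finite index subgroup of $\Aut(R)$. In particular, $\Aut(R)$ is a non-elementary hyperbolic group. A finite normal subgroup of it meets $R$ trivially, hence commutes with $R$, and is therefore trivial. A non-elementary hyperbolic group without non-trivial finite normal subgroups contains hyperbolically embedded free subgroups of every finite rank \cite[Theorem 6.14]{DGO}. These are almost malnormal \cite[Proposition 4.33]{DGO}, and thus malnormal, being torsion-free.

Choose one of rank $k|\Out(R)|+1$ in $\Aut(R)$. Some $k+1$ of its basis elements $x_0,\ldots,x_k$ have the same image in $\Out(R)$. Then $E=\langle x_0^{-1}x_1,\ldots,x_0^{-1}x_k\rangle$ is a free factor of it and lies in $R$. Free factors are malnormal, so $E$ is malnormal in $\Aut(R)$. This implies both parts of \eqref{eq:rigid}.
\end{proof}

We turn to Higman's group. Its subgroups $B_{ab}=\langle a,b\rangle$, $B_{bc}$, $B_{cd}$ and $B_{da}$ are copies of the Baumslag--Solitar group $BS(1,2)$, the subgroup $L=\langle a,c\rangle$ is free of rank two, and
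$$H=H'*_LH'',\qquad H'=B_{ab}*_{\langle b\rangle}B_{bc},\qquad H''=B_{cd}*_{\langle d\rangle}B_{da};$$
see \cite[I.1.4]{Serre}. Let $\sigma$ be the automorphism $a\mapsto b\mapsto c\mapsto d\mapsto a$. By a theorem of Martin \cite{Martin}, every automorphism of $H$ is the product of an inner automorphism and a power of $\sigma$. Recall that $q=ac^2$.

\begin{lemma}\label{lem:q}
Let $m\geq1$.
\begin{enumerate}
\item No conjugate of $q^m$ lies in $B_{ab}$, $B_{bc}$, $B_{cd}$ or $B_{da}$.
\item If $g\sigma^i(q^m)g^{-1}=q^m$ with $g\in H$ and $0\leq i\leq3$, then $i=0$ and $g\in\langle q\rangle$. In particular, $H$ has trivial centre.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u\in L$ have non-zero exponent sums in both $a$ and $c$. We claim that if $g\in H'\cup H''$ and $g^{-1}ug\in L$, then $g\in L$. Applying $\sigma^2$ if necessary, we may assume that $g\in H'$.

In the Bass--Serre tree of $H'$, the $L$-translates of the edge $\langle b\rangle$ form a copy of the Bass--Serre tree of $\langle a\rangle*\langle c\rangle$. The element $u$ is hyperbolic on it. The axes of both $u$ and $g^{-1}ug$ lie in this subtree, so $g$ takes some edge of the subtree to an edge of the subtree. Multiplying $g$ on both sides by elements of $L$, and conjugating $u$ accordingly, we reduce to the case $g=b^k$.

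Write $u=s_1\cdots s_t$ and $b^{-k}ub^k=s'_1\cdots s'_{t'}$ as alternating products of non-trivial powers of $a$ and $c$. By the normal form theorem in $H'$, we have $t=t'$, the syllables $s_i$ and $s_i'$ lie in the same factor, and there are integers $k_0,\ldots,k_t$ with
$$k_0=k_t=k,\qquad b^{k_{i-1}}s_i'=s_ib^{k_i}.$$
If $s_i$ is a power of $a$, comparing exponent sums of $b$ in $B_{ab}$ gives $k_{i-1}=k_i$. If $s_i=c^j$, comparing exponent sums of $c$ in $B_{bc}$ gives $s_i'=c^j$, and then $k_{i-1}=2^jk_i$. Hence $k=2^ek$, where $e\neq0$ is the exponent sum of $c$ in $u$. So $k=0$, which proves the claim.

By the claim, the fixed set of such an element $u$ in the Bass--Serre tree of $H'*_LH''$ is the single closed edge $L$. Suppose that $q^m\in gBg^{-1}$ with $B=B_{ab}$ or $B_{bc}$. Then $q^m$ fixes the vertex $gH'$, so $g\in H'$. This is impossible, as $q^m$ is hyperbolic in the tree of $H'$. The other two cases of (1) are symmetric.

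For (2), if $i$ is odd then $\sigma^i(q^m)$ is $(bd^2)^m$ or $(db^2)^m$. These elements are hyperbolic in the tree of $H'*_LH''$, whereas $q^m$ is elliptic. If $i$ is even, then $q^m$ and $\sigma^i(q^m)$ both fix only the edge $L$, so $g\in L$. Exponent sums in $L$ exclude $i=2$, and the centralizer of $q^m$ in $L$ is $\langle q\rangle$. Finally, a central element of $H$ lies in $\langle q\rangle$ and commutes with $a$, so it is trivial.
\end{proof}

\begin{lemma}\label{lem:W}
The module $W$ has the following properties.
\begin{enumerate}
\item If $\theta\in\Aut(H)$ and $\theta(q)w=2w$ for some $0\neq w\in W$, then $\theta$ is inner. If $\theta=\id$, then $w\in\Z[\frac12]w_0$.
\item $H^0(K;W)=H^1(K;W)=0$, and the classes $\omega_i$ are linearly independent over $\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The element $\theta(q)$ permutes the finite support of $w$ in $H/\langle q\rangle$. If $h\langle q\rangle$ lies in the support, then $\theta(q)^m=hq^kh^{-1}$ for some $m\geq1$ and $k\in\Z$. This element multiplies the corresponding coordinate of $w$ by $2^k$, so $k=m$. Both assertions now follow from Lemma \ref{lem:q}(2) and Martin's theorem.

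(2) Let $B$ be one of the four Baumslag--Solitar subgroups. By Lemma \ref{lem:q}(1), $B$ acts freely on $H/\langle q\rangle$, so $W$ is a free $\Z[\frac12]B$-module. In particular, none of $a,b,c,d$ fixes a non-zero element of $W$, and $H^0(K;W)=0$. Since $B$ is finitely presented and one-ended, we also have $H^1(B;W)=0$.

Let $\zeta$ be a $1$-cochain on $K$ whose coboundary vanishes on the three $2$-cells other than $\varepsilon$. On the presentation complexes of $B_{ab}$, $B_{bc}$ and $B_{cd}$, it is the coboundary of elements $w_{ab},w_{bc},w_{cd}\in W$, respectively. The difference $w_{ab}-w_{bc}$ is fixed by $b$, and $w_{bc}-w_{cd}$ is fixed by $c$, so the three elements coincide. These three subcomplexes contain all the edges of $K$, and therefore $\zeta$ is a coboundary.

It follows that $H^1(K;W)=0$. It also follows that no non-zero $2$-cochain supported on $\varepsilon$ is a coboundary. The elements $a^iw_0$ are linearly independent because the cosets $a^i\langle q\rangle$ are distinct, and hence so are the $\omega_i$.
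\end{proof}

The last lemma concerns the complex $Y$ of Section \ref{model}. It is the reason for taking five copies of $F$ in the definition of $A$.

\begin{lemma}\label{lem:Y}
The complex $Y$ has the following properties.
\begin{enumerate}
\item $H^3(Y;\Z\Lambda\otimes M)=0$ for every abelian group $M$.
\item The restriction map $H^4(Y;\Pi)\to\Hom_\Lambda(\Pi,\Pi)$ is injective.
\item No based self-map of $Y$ induces the identity on $\Lambda$ and $-\id$ on $\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any abelian group $M$, the cohomology $H^*(F;\Z F\otimes M)$ is concentrated in degree $1$. Taking one factor at a time, we see that $H^*(F^5;\Z[F^5]\otimes M)$ is concentrated in degree $5$. As $F^5$ is normal in $A$, the Hochschild--Serre spectral sequence gives
\begin{equation}\label{eq:vanish}
H^j(A;\Z\Lambda\otimes M)=0\qquad\text{for }j\leq4 .
\end{equation}
A $K(\Lambda,1)$ is obtained from a $K(A,1)$ by attaching cells of dimension at most $2$. So restriction from $\Lambda$ to $A$ is injective in cohomology in degrees at least $3$, for all coefficients. Since $Y$ is the $4$-skeleton of a $K(\Lambda,1)$, this proves (1).

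The kernel in (2) is $H^4(\Lambda;\Pi)$, so it suffices to show that $H^4(A;\Pi)=0$. All the $4$-cells of $Y$ lie in $Y_A$. Hence the free modules $C'_j=\Z\Lambda\otimes_{\Z A}C_j(\widetilde Y_A)$ form an exact sequence
$$0\to\Pi\to C'_4\to C'_3\to C'_2\to C'_1\to C'_0 .$$
By \eqref{eq:vanish} and dimension shifting, $H^4(A;\Pi)$ is a quotient of $H^0(A;\partial C_1')\subset H^0(A;C_0')=0$.

For (3), a self-map inducing the identity on $\Lambda$ is homotopic to one that is the identity on the $3$-skeleton, because $\pi_2(Y)=\pi_3(Y)=0$. On $C_4(\widetilde Y)$ it then has the form $\id+h$, with $h\colon C_4(\widetilde Y)\to\Pi$. If it induced $-\id$ on $\Pi$, multiplication by $2$ on $\Pi$ would factor through a free $\Z\Lambda$-module. But $\Lambda$ contains $\Z/3$, and dimension shifting along $C_*(\widetilde Y)$ gives
$$H_2(\Z/3;\Pi)\cong H_7(\Z/3;\Z)\cong\Z/3,$$
on which multiplication by $2$ is not zero.
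\end{proof}

\end{document}
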